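\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\tO}{\widetilde O}
\newcommand{\lift}{\mathrm{lift}}

\title{Bin Packing and Load Balancing with a Sublogarithmic Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that packs items of integer size into
\[
\LP+O\bigl(\sqrt{\log\OPT}\cdot(\log\log C)^{c}\bigr)
\]
bins of capacity $C$, where $\LP$ is the value of the configuration LP and $c$ is an absolute constant. The best previous additive error is $O(\log\OPT)$, due to Hoberg and Rothvoss. For 3-partition instances that bound dates back to Karmarkar and Karp in 1982. Our error is $(\log\OPT)^{1/2+o(1)}$ whenever the sizes have $2^{(\log\OPT)^{o(1)}}$ bits, and in particular when they are polynomially or quasi-polynomially bounded in $\OPT$. For sizes of unrestricted bit length we do not improve the logarithmic bound.

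For load balancing with arbitrary processing times we obtain additive error $\epsilon p_{\max}$ in fully polynomial time. For makespan minimization the price is roughly $\sqrt{\log m}$ additional machines. For the Santa Claus problem it is roughly $\sqrt{\log n}$ machines that miss the guarantee.

The algorithm uses a new relaxation, which reserves small sets of patterns that can later be switched to cancel rounding errors. We bound its value by showing that dual solutions are almost linear at almost all scales.
\end{abstract}

\section{Introduction}

For the basic packing and scheduling problems a factor of $1+\epsilon$ has been achievable for decades. What remains open is how close an efficient algorithm can get in absolute terms. Buchem, Rohwedder, Vredeveld and Wiese~\cite{BRVW} studied this question for load balancing on identical machines. For every fixed $\epsilon$ they achieve an additive error of $\epsilon p_{\max}$ in the loads, where $p_{\max}$ is the largest processing time. They also point out that the running time cannot be polynomial in $1/\epsilon$ unless $\mathrm P=\mathrm{NP}$. If the loads have to be essentially optimal, the error must therefore go into the number of machines. This leads to bin packing.

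\begin{defn}
In \emph{bin packing} we are given $n$ items with sizes in $\{1,\dots,C\}$. A \emph{configuration} is a set of items of total size at most $C$. We write $\OPT$ for the least number of configurations that cover all items, and $\LP$ for the least total weight of a fractional cover by configurations~\cite{GG}.
\end{defn}

Karmarkar and Karp~\cite{KK} showed how to find a packing with $\LP+O(\log^2\OPT)$ bins. Rothvoss~\cite{R13} reduced the error to $O(\log\OPT\log\log\OPT)$, and Hoberg and Rothvoss~\cite{HR} reduced it to $O(\log\OPT)$. On 3-partition instances, where all sizes lie strictly between $C/4$ and $C/2$, the method of Karmarkar and Karp already gives $O(\log\OPT)$. To our knowledge nothing better was known for these instances, even when $C$ is polynomial in $n$, which is the classical strongly NP-hard case.

There is a reason why progress stopped at a logarithm. Rounding a fractional 3-partition is closely related to the discrepancy of three permutations~\cite{EPR}, and this discrepancy can be $\Omega(\log n)$~\cite{NNN}. As a consequence, an algorithm that only uses the patterns in the support of a given LP solution can be forced to lose $\Omega(\log n)$ bins~\cite{EPR,NNN}. Hoberg and Rothvoss note that any improvement has to rule out that such permutations can be realized by item sizes, and Rothvoss conjectures that the additive integrality gap is $\Theta(\log n)$~\cite{HR}.

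\paragraph{Variations.}
Besides bin packing we consider two problems in which $n$ jobs with rational processing times are assigned to $m$ identical machines. In \emph{makespan minimization} the largest load is minimized, and we allow the algorithm a few additional machines. In the \emph{Santa Claus} problem the smallest load is maximized, and we allow the algorithm to give up on a few machines. In both cases we compare to the optimum on exactly $m$ machines.

\paragraph{Our contribution.}
We give a deterministic algorithm that runs in time polynomial in $n$ and $\log C$ and uses
\[
\LP+O\bigl(\sqrt{\log\OPT}\cdot(\log\log C)^c\bigr)
\]
bins (Corollary~\ref{cor:bp}). The error is $o(\log\OPT)$ as long as the sizes have at most $2^{(\log\OPT)^{\delta}}$ bits, for an absolute constant $\delta>0$. This does not refute the conjecture of Rothvoss, but it shows that instances attaining the conjectured gap need longer sizes than that. For the two load balancing problems no assumption on the numbers is needed (Corollaries~\ref{cor:ms} and~\ref{cor:sc}). We have not optimized $c$ or the running time, and the algorithm is not practical.

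All three results follow from one theorem on rounding weighted triples of integers with sum zero (Theorem~\ref{thm:main}). Known methods lose a constant at each of logarithmically many scales. We avoid this loss in two ways.

First, a triple may be much more crowded in one coordinate than in another. Then a large surplus in the crowded coordinate can be created at almost no cost. Only two permutations remain to be balanced, and a constant error suffices to reduce the number of fractional variables by a factor of $2^{\Omega(\sqrt{\log\OPT})}$.

Second, for the remaining triples we introduce a relaxation that we call the \emph{kit-LP}. A kit is a small collection of triples, usually outside the original support, that can be rearranged after the rounding in order to cancel the error on one dyadic interval. The kit-LP decides for each interval whether to buy kits or to pay for the error. Kits are cheap wherever the dual prices are almost linear in the sizes, and our main structural result says that this is the case at almost all scales.

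\paragraph{Other related work.}
The first asymptotic approximation scheme for bin packing is due to Fernandez de la Vega and Lueker~\cite{FL}. A recent preprint of OpenAI~\cite{OAI} shows that the additive gap is unbounded and that every constant additive error is NP-hard to achieve. Doron-Arad~\cite{DA} strengthens both bounds to $\Omega(\log^*\OPT)$ and reduces general instances to 3-partition instances. Our passage from configurations to triples uses the same partial sums as his reduction and as the arc-flow model~\cite{VdC}. For load balancing without additional machines, Jansen, Ohnesorge and Schumacher~\cite{JOS} obtain the guarantee of~\cite{BRVW} in time $f(1/\epsilon)\cdot n^{O(1)}$.

Several of our tools adapt known ideas. These are iterated rounding~\cite{BF}, bitwise rounding~\cite{LSV}, the pairing argument for two permutations~\cite{Sp} and decompositions into short cycles~\cite{Chu}. Kits are absorbers in the sense of~\cite{RRS}. The principle that almost additive dual functions are almost linear is a quantitative relative of the interval lemma of Gomory and Johnson~\cite{GJ}. Summing deviations from linearity over scales is familiar from harmonic analysis~\cite{Dor}.

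\section{A new relaxation}\label{sec:relax}

A \emph{triple} is a vector $\rho\in\mathbb Z^3$ with $\rho_1+\rho_2+\rho_3\le0$. We place its coordinates on three separate copies of the real line, and call a point on one of these lines a \emph{position}. For a position $t$ on line $i$ let $T_\rho(t)=1$ if $\rho_i>t$, and $T_\rho(t)=0$ otherwise. For a weighted family $w$ of triples we call $T_w=\sum_\rho w_\rho T_\rho$ its \emph{tail} and write $|w|$ for its total weight.

\begin{defn}
In the \emph{triple rounding problem} we are given $N$ distinct \emph{input triples} $\tau$ with $\tau_1+\tau_2+\tau_3=0$ and $|\tau_i|<2^H$, together with rational weights $\nu_\tau>0$. A \emph{rounding with error $k$} is a multiset $\xi$ of arbitrary triples such that $|\xi|\le|\nu|+k$ and $T_\xi(t)\ge T_\nu(t)-k$ for all positions $t$.
\end{defn}

Logarithms are binary, and in asymptotic bounds they are taken to be at least $1$. By increasing $H$ we may assume that it is a power of two and exceeds a suitable absolute constant. Note that $\log N<3H$. We set
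\[
L=100\log H,\qquad Q=2^L,\qquad J=\lceil\sqrt{\log N}\rceil+10L,\qquad K=2^J\ge Q^{10}.
\]
The notation $\tO$ hides factors $L^{O(1)}$. Our goal is an error of $\tO(J)$.

Let $\Omega$ be the union of the intervals $[-2^H,2^H)$ on the three lines. It suffices to bound the tail on $\Omega$, since $T_\nu$ is constant to the left of $\Omega$ and zero to its right. A \emph{node} of \emph{height} $v(I)=v\in\{0,\dots,H\}$ is an interval $I=[a2^v,(a+1)2^v)$ with $a\in\mathbb Z$ on one of the lines. The nodes form binary trees whose roots have height $H$, and we count a node among its own ancestors. We write $|I|$ for the length of an interval and $cI$ for the concentric interval of length $c|I|$. An expression such as $\tau_i\in3I$ always refers to the line $i$ of $I$.

We use an integer $E=O(L^4)$ with $E\ge L^3$ that comes from Lemma~\ref{lem:tree}, whose proof does not depend on this section. That lemma also rounds all weights to multiples of $1/Q$ with error $1$. Hence we assume $\nu_\tau\ge1/Q$ for all input triples.

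\subsection{Stopping crowded triples}

Let $\lift(\tau,i,v)$ be the triple obtained from $\tau$ as follows. Each of the two coordinates other than $\tau_i$ is raised to the right end of its node of height $v$, and $\tau_i$ is lowered so that the sum stays zero. All coordinates are then multiples of $2^v$, and $\tau_i$ has dropped by at most $2^{v+1}$.

Initially all input triples are \emph{running}. For each $v=H,H-1,\dots,1$ we perform $3H$ rounds of the following two steps.
\begin{enumerate}
\item Every node $I$ of height $v$ splits one vote equally among the running triples with $\tau_i\in3I$, if there are any. Whenever $\tau$ receives a vote $\omega$ from a node on line $i$, we transfer weight $\omega/Q^2$ from $\tau$ to $\lift(\tau,i,v)$.
\item Consider a running triple $\tau$, a line $i$, and the node $B$ of height $v$ containing $\tau_i$. Suppose that in this round the triples $\tau'$ with $\tau'_i\in B$ and $\tau'_i\le\tau_i$ received at least $K^{10}$ votes in total from nodes on the other two lines. Then $\tau$ is \emph{stopped}. We set $u(\tau)=v$ and call $i$, $B$ and $[\tau_i,\sup B)$ its \emph{stop line}, \emph{stop node} and \emph{stop interval}. If several lines qualify, we choose one.
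\end{enumerate}
Triples that are never stopped get $u(\tau)=0$. A node $I$ is \emph{dense} if at least $K$ input triples satisfy $\tau_i\in3I$ and $u(\tau)<v(I)$. Ancestors of dense nodes are dense.

\begin{lem}\label{lem:stop}
\begin{enumerate}
\item[(a)] Each input triple loses weight at most $1/(2Q)$. The tail decreases by at most $1$ at every position, and it increases by at least $K^9$ on every stop interval.
\item[(b)] Each dense node $I$ has a set of \emph{witnesses} $\tau$ with $\tau_i\in3I$ and $u(\tau)\le v(I)$, which carry weights $\omega_I(\tau)\le1/K$ of total at least $1/2$. For every node $I'$, on a line $i'$, we have
\[
\sum_{I:\,v(I)=v(I')}\ \sum_{\tau:\,\tau_{i'}\in I'}\omega_I(\tau)\le K^{11}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
There are $3H^2$ rounds, and in each round a triple receives votes from at most nine nodes. The lifts caused by $I$ in one round decrease the tail only on $7I$, and there by at most $1/Q^2$. On a stop interval the raised coordinates contribute at least $K^{10}/Q^2$. This proves (a).

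Let $I$ be dense. In every round at its height it votes for at least $K$ triples. Since $3H>\log N$, there is a round in which at least half of them survive. We take these survivors as witnesses and their votes as weights. Now fix $I'$ and a round. The stopping rule did not apply to the rightmost survivor in $I'$, so the survivors in $I'$ received fewer than $K^{10}$ votes from the other lines. Only three nodes on the line of $I'$ can vote for them. Hence the sum is at most $3HK^{10}+3$.
\end{proof}

\subsection{The kit-LP}

Let $u(\tau)\le v\le H$. A \emph{move} of $\tau$ at scale $v$ is a triple $\rho$ with $\|\rho-\tau\|_\infty\le10\cdot2^v$ whose coordinates are multiples of $2^{\max(v-L,0)}$. All lifts used above are moves, and so is every input triple that was not stopped. A node is \emph{active} if its interior contains a coordinate of some move. Ancestors of active nodes are active, and nodes of height $0$ are inactive.

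Let $I$ be a node of height $v\ge1$ on line $1$ with midpoint $g$, and let $b,c$ be integers with $g+b+c=0$. The corresponding \emph{kit} $\kappa$ for $I$ is the multiset that contains, for each $s=2^{v-q}$ with $q=1,\dots,\min(v,L)$, the two pairs
\[
\{(g,b,c),\ (g,b+s,c-s)\}\qquad\text{and}\qquad\{(g-s,b+s,c),\ (g+s,b,c-s)\}.
\]
Replacing one of these pairs by a second copy of the other is called a \emph{$q$-switch}. It does not affect lines $2$ and $3$, and on line $1$ it changes the tail by $\pm(\mathbf 1_{[g,g+s)}-\mathbf 1_{[g-s,g)})$. Kits on the other lines are defined symmetrically. An input triple \emph{supplies} $\kappa$ if all members of $\kappa$ are moves of it at scale $v$.

The kit-LP has a variable $x_{\tau\rho}$ for each move $\rho$ of $\tau$, a variable $y_{\tau\kappa}$ for each kit that $\tau$ supplies, and variables $\alpha_I,\lambda_I,\zeta_I$ for the active nodes and their children. All of these are nonnegative. It minimizes a further variable $k$ subject to
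\begin{align}
\sum_\rho x_{\tau\rho}+\sum_\kappa|\kappa|\,y_{\tau\kappa}&\le\frac1{2Q}&&\forall\tau,\label{lp:supply}\\
\sum_{\tau}\sum_{\kappa\text{ for }I}y_{\tau\kappa}&=12E\,\alpha_I&&\forall I,\label{lp:kits}\\
\alpha_I+\lambda_{I'}+\lambda_{I''}&\ge1&&\forall\text{ active }I\text{ with children }I',I'',\label{lp:cover}\\
\zeta_{I'}&\ge\alpha_I-\alpha_{I'}&&\forall\text{ active }I\text{ with child }I',\label{lp:end}\\
k+\mathrm{gain}(t)&\ge12E\sum_{I\ni t}(\lambda_I+\zeta_I)&&\forall t\in\Omega,\label{lp:tail}
\end{align}
where
\[
\mathrm{gain}=\sum_{\tau,\rho}x_{\tau\rho}(T_\rho-T_\tau)+\sum_{\tau,\kappa}y_{\tau\kappa}\sum_{\rho\in\kappa}(T_\rho-T_\tau).
\]
In words, a little weight of each input triple may be turned into moves and kits. Each active node either receives kits or pays for a surplus on one of its children. A further surplus is due wherever a sequence of nodes with kits ends.

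There are $NH^{O(1)}$ variables. Both sides of~\eqref{lp:tail} are step functions with $NH^{O(1)}$ steps, so the kit-LP can be solved in polynomial time.

\subsection{The value of the relaxation}

We give sketches here and detailed proofs in Appendix~\ref{apx:relax}. The dual variables of~\eqref{lp:tail} form a probability measure $\mu$ on $\Omega$ whose density is constant on each node of height $0$. Let $f_i(t)$ be the measure of line $i$ to the left of $t$, and let $f(\rho)=\sum_if_i(\rho_i)=\int T_\rho\,d\mu$. The dual variables $\pi_\tau\ge0$ of~\eqref{lp:supply} satisfy
\begin{equation}\label{eq:dual}
f(\rho)\le f(\tau)+\pi_\tau\qquad\text{for all moves $\rho$ of $\tau$.}
\end{equation}
Fix any $\mu$ and $\pi$ with these properties such that the density of $\mu$ is positive on $\Omega$. Let $\Pi=\sum_\tau\pi_\tau$. Let $F_i$ be the inverse of $f_i$ on $[-2^H,2^H]$, extended to all reals with slope $1$.

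We measure how far the prices around an input triple $\tau$ are from being linear. Put $z_i=f_i(\tau_i)$ and $M=2^{-j}$. Let $\eta_j(\tau)$ be the least $\eta<1$ such that $\pi_\tau\le\eta M$ and, for some common slope $\sigma>0$ and all $i$,
\[
[z_i-M,z_i+M]\subseteq f_i(\mathbb R)\qquad\text{and}\qquad\int_{-M}^{M}|F_i(z_i+h)-\tau_i-\sigma h|\,dh\le\eta\,\sigma M^2 .
\]
If there is no such $\eta$, let $\eta_j(\tau)=1$. We write $U_i(\tau,v)=[\tau_i-6\cdot2^v,\tau_i+6\cdot2^v]$.

\begin{lem}\label{lem:flat}
There is a set $Z$ of positions with $\mu(Z)\le K^{-19}$ and the following property. Let $u(\tau)\le v\le H$ and $h_0\ge\max(4^{-H},\pi_\tau)$. Suppose that $\mu(U_i(\tau,v))\le h_0$ and $U_i(\tau,v)\not\subseteq Z$ for all $i$. Then
\[
\sum_{j:\ h_0\le2^{-j}\le2^{11}}\eta_j(\tau)=\tO(J).
\]
\end{lem}
\begin{proof}[Proof sketch]
For each coordinate we compare the distance to the right and the distance to the left that carry a given measure $h$. By~\eqref{eq:dual}, if one coordinate has the shorter distance on its right, then both others have the shorter distance on their left. So every asymmetry makes the sum of the three signed asymmetries positive. At a $\mu$-random position, however, the signed asymmetries at successive scales behave like martingale increments. Hence, unless a coordinate lies in a small exceptional set, the six distances almost agree at most scales. Then~\eqref{eq:dual} makes them almost additive in $h$, and therefore almost linear.
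\end{proof}

For a dense node $I$ define $j(I)$ by $2^{10}\mu(3I)\le2^{-j(I)}<2^{11}\mu(3I)$, and let
\[
\eta(I)=\min\{\eta_{j(I)}(\tau):\ \tau_i\in3I,\ u(\tau)\le v(I)\}.
\]
The \emph{light child} $I^-$ of a node $I$ is its child of smaller measure, with ties broken arbitrarily.

\begin{lem}\label{lem:sum}
We have $\sum_{I\text{ dense}}\eta(I)\,\mu(I^-)\le\tO(J)+\Pi/Q^2$.
\end{lem}
\begin{proof}[Proof sketch]
By Lemma~\ref{lem:stop}(b) the witnesses cannot concentrate on $Z$. So for most positions, some node close to the lowest dense ancestor has a witness to which Lemma~\ref{lem:flat} applies. This one witness bounds $\eta$ for all higher ancestors.
\end{proof}

\begin{lem}\label{lem:value}
The kit-LP has value at most $\tO(J)$.
\end{lem}
\begin{proof}[Proof sketch]
Against given dual prices we buy kits at the dense nodes with small $\eta(I)$. At all other active nodes we pay on the light child. For linear prices a kit would be free, and Lemma~\ref{lem:sum} bounds the total deviation from this case.
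\end{proof}

\section{Rounding the relaxation}\label{sec:round}

We use two rounding lemmas, both proved in Appendix~\ref{apx:round}. For a function $\Phi$ on the positions, $\Phi_I$ denotes its average over the node $I$.

\begin{lem}\label{lem:tree}
There is an integer $E=O(L^4)$ with $E\ge L^3$ for which the following holds. Consider rational variables, each of which is the weight of a multiset of at most $4L$ triples with coordinates in $[-11\cdot2^H,11\cdot2^H]$. Suppose that the variables are partitioned into classes and that every node of positive height has a \emph{designated} child. In polynomial time we can round each variable up or down to an integer such that, with $\Phi$ denoting the change of the tail,
\begin{enumerate}
\item[(a)] the sum of each class changes by at most $E$, and $|\Phi_I|\le E$ for each root $I$;
\item[(b)] $|\Phi_{I'}-\Phi_I|\le E$ whenever $I'$ is a child of $I$ or is reached from $I$ along designated children.
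\end{enumerate}
\end{lem}

Applying (a) to a root far to the left shows that the total weight changes by at most $E$. Also, $|\Phi|\le(H+1)E\le Q$ everywhere. So by scaling we can round weights to multiples of $1/Q$ with error $1$, as claimed in Section~\ref{sec:relax}.

\begin{lem}\label{lem:thin}
Given nonnegative rational weights on the stopped input triples, we can compute in polynomial time new nonnegative weights such that each node is the stop node of fewer than $K^7$ triples of fractional weight. The total weight changes by $O(J)$. The tail changes by at most $K^8$ on the stop intervals and by $O(J)$ elsewhere.
\end{lem}

\subsection{The algorithm}

We run the stopping procedure, solve the kit-LP, and transfer weight from the input triples to moves and kits as prescribed by $x$ and $y$. By Lemma~\ref{lem:stop}(a) and~\eqref{lp:supply} no weight becomes negative. The weights of input triples, moves and kits are kept as separate variables. Then we perform four steps.

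\emph{Step 1.} Apply Lemma~\ref{lem:thin}.

\emph{Step 2.} For each stopped input triple $\tau$, with stop line $i$, transfer weight $K^{-8}$ to $\lift(\tau,i,u(\tau))$. If the fractional part of the weight of $\tau$ is smaller than this, transfer only the fractional part. We call $\tau$ \emph{residual} if its weight is still fractional afterwards.

\emph{Step 3.} Apply Lemma~\ref{lem:tree} to all variables. The kits for each node form one class, and the remaining variables form another. At an active node we designate the child with the smaller value of $\lambda$. Inside a maximal inactive node $B$ we proceed as follows. For $t\in B$ let $r(t)$ be the number of residual triples whose coordinate lies in $B$ and is at most $t$. For each value $r$ of this function we put mass $(r+1)^{-2}$ on one node of height $0$ on which the value is attained. Within $B$ we always designate the child of larger mass.

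\emph{Step 4.} Call a node $I$ \emph{equipped} if $\alpha_I\ge1/2$, or if $\alpha_I\ge1/4$ and its parent is equipped. Equipped nodes are active by~\eqref{lp:kits}. Let $\Phi$ be the change of the tail in Step~3, and let $\Phi'$ be $\Phi$ plus the effect of the switches made so far. The \emph{coefficient} of a node $I$ with right child $I'$ is $\Phi'_{I'}-\Phi'_I$. A $q$-switch at $I$ changes it by $\pm2^{1-q}$. We process the equipped nodes from the top down. At a node of height $v$ we first use $1$-switches to bring the absolute value of the coefficient below $1$. We then use at most one $q$-switch for each $q\ge2$ to bring it below $2^{1-\min(v,L)}$.

\subsection{Correctness and running time}

\begin{lem}\label{lem:switch}
Step 4 can be carried out. It changes the coefficient of a node that is not equipped by at most $L^2$, and only if that node has an equipped ancestor at most $L$ levels above it.
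\end{lem}
\begin{proof}
A $q$-switch at $I$ adds a function with values in $\{0,\pm1\}$. This function is supported on $I$, has average zero, and is constant on the nodes $q$ levels below $I$. Apart from the coefficient of $I$, it therefore affects only descendants fewer than $q$ levels below $I$, and each of them by at most $1$. In particular, $1$-switches affect no other node. So the switches at the proper ancestors of a node change its coefficient by at most $L^2$, and only ancestors within $L$ levels matter.

By Lemma~\ref{lem:tree}(b) an equipped node thus needs at most $E+L^2\le2E$ switches of each kind. By~\eqref{lp:kits} its kits had weight at least $3E$, so by Lemma~\ref{lem:tree}(a) it has at least $2E$ kits.
\end{proof}

\begin{lem}\label{lem:error}
After Step 4, every $t\in\Omega$ satisfies
\[
|\Phi'(t)|\le12E\sum_{I\ni t}(\lambda_I+\zeta_I)+O\bigl(E\log(r(t)+2)\bigr).
\]
\end{lem}
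\begin{proof}
Consider the path from a root to the node of height $0$ containing $t$. Then $\Phi'(t)$ is the average over the root, which is at most $E$ in absolute value, plus the signed coefficients along the path. The equipped nodes contribute $O(1)$ in total.

Let $b$ be the number of maximal runs of equipped nodes on the path. Each run starts with a node with $\alpha\ge1/2$ and is followed by a node with $\alpha<1/4$. Hence $b\le4\sum_{I\ni t}\zeta_I$ by~\eqref{lp:end}. By Lemma~\ref{lem:switch} the switches change the contribution of the other nodes by at most $bL^3\le bE$. It remains to bound the contribution of these nodes to $\Phi$.

Let $a$ be the number of active nodes that are not equipped and at which the path does not follow the designated child. By~\eqref{lp:cover} the path then enters a child with $\lambda\ge1/4$, so $a\le4\sum_{I\ni t}\lambda_I$. Cutting the path after each such node splits the active nodes that are not equipped into at most $a+b+1$ pieces. By Lemma~\ref{lem:tree}(b) each piece contributes at most $2E$.

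Finally, let $B$ be the maximal inactive node containing $t$. The only fractional variables with a coordinate in the interior of $B$ are residual triples. So on $B$ the function $\Phi$ depends only on $r(\cdot)$. The path from $B$ to the node of mass $(r(t)+1)^{-2}$ avoids the designated child at most $1+2\log(r(t)+1)$ times. Therefore $|\Phi(t)-\Phi_B|=O(E\log(r(t)+2))$.
\end{proof}

The last term in Lemma~\ref{lem:error} is paid for by Step 2.

\begin{lem}\label{lem:lift}
Step 2 increases the tail at $t$ by at least $r(t)K^{-8}-2$.
\end{lem}
\begin{proof}
A triple with stop node $B'$ causes a decrease only in $5B'$. So the total decrease at $t$ is at most $5HK^7\cdot K^{-8}\le1$.

Let $B$ be the maximal inactive node containing $t$, on line $i$, and let $\tau$ be counted in $r(t)$. The node of height $u(\tau)\ge1$ containing $\tau_i$ is active, since its midpoint is a coordinate of a move of $\tau$. Hence it contains $B$. Unless $i$ is the stop line of $\tau$, the lift therefore raises $\tau_i$ past $t$ with weight $K^{-8}$. If $i$ is the stop line, then the stop node is an ancestor of $B$. This is the case for at most $HK^7$ residual triples.
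\end{proof}

\begin{thm}\label{thm:main}
There is a deterministic algorithm for the triple rounding problem that computes a rounding with error $O(\sqrt{\log N}\,(\log H)^c)$, for an absolute constant $c$. Its running time is polynomial in $N$, $H$ and the encoding length of $\nu$.
\end{thm}
\begin{proof}
We add up the changes of the tail at a position $t\in\Omega$. The initial rounding to multiples of $1/Q$ loses at most $1$. By Lemmas~\ref{lem:stop} and~\ref{lem:thin}, the stopping procedure and Step~1 together lose $O(J)$. By~\eqref{lp:tail} and Lemmas~\ref{lem:value} and~\ref{lem:error}, the transfers of the kit-LP and Steps~3 and~4 together lose at most $\tO(J)+O(E\log(r(t)+2))$. The second term is $\tO(J)$ if $r(t)\le K^{10}$, and otherwise it is smaller than the gain from Lemma~\ref{lem:lift}.

Transfers and switches preserve the total weight, so it changes by $O(J+E)$. The error is therefore $\tO(J)$. All steps work with $NH^{O(1)}$ triples and nodes.
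\end{proof}

\section{Applications}

A rounding $\xi$ with integer error $k$ satisfies, for all $i$ and $t$,
\begin{equation}\label{eq:two}
\xi(\rho_i>t)\ge\nu(\tau_i>t)-k\qquad\text{and}\qquad\xi(\rho_i\le t)\le\nu(\tau_i\le t)+2k,
\end{equation}
where $\xi(\cdot)$ and $\nu(\cdot)$ denote the weight of the triples with the stated property. We also use the result of Karmarkar and Karp~\cite{KK} that a solution of the configuration LP of value at most $\LP+1$ can be computed in deterministic polynomial time. By linear algebra we may assume that it uses no more configurations than there are items.

\begin{cor}\label{cor:bp}
There is a deterministic algorithm for bin packing with running time polynomial in $n$ and $\log C$ that uses at most $\LP+O(\sqrt{\log\OPT}\,(\log\log C)^c)$ bins.
\end{cor}
\begin{proof}
Let $S_0\le\LP$ be the total size divided by $C$, and let $S=\lceil S_0\rceil+1$. Items smaller than $C/S$ are added at the end by First Fit. If this opens a new bin, then all bins but one are filled to at least $(1-1/S)C$, so there are at most $S_0+2$ bins.

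At most $S^2$ items remain, and a configuration contains at most $S$ of them. We compute an LP solution of value $X\le\LP+1$ for these items. For each configuration in its support, with sizes $s_1,s_2,\dots$ and partial sums $a_j=s_1+\dots+s_j$, we create the triples $(s_j,a_{j-1},-a_j)$ with the weight of the configuration. Equal triples are merged. Theorem~\ref{thm:main}, with $N\le S^3$ and $H=O(\log C)$, gives a rounding $\xi$ whose error $k$ is of the claimed order.

We view $\rho\in\xi$ as the interval $[\rho_2,-\rho_3)$, whose length is at least $\rho_1$. For each integer $t$, \eqref{eq:two} gives
\[
\xi(\rho_2\le t)-\xi(-\rho_3\le t)\le\nu(\tau_2\le t<-\tau_3)+3k\le X+3k .
\]
We discard the triples with $\rho_1\le0$, those with $\rho_2<0$, and those with $\rho_3<-C$. There are at most $2k$ of each kind, and only the first kind can contribute negatively to the left-hand side. The remaining intervals lie in $[0,C)$ and cover each point at most $X+5k$ times. Greedy interval coloring splits them into $X+5k$ families of disjoint intervals, and these are our bins.

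For each $t\ge1$, the number of remaining intervals of length at least $t$ is at least the number of items of size at least $t$, minus $7k$. So all items except the $7k$ largest can be matched to intervals in which they fit. Giving each of these $7k$ items its own bin yields at most $X+12k$ bins.
\end{proof}

For the load balancing problems let $0<\epsilon<1$. We round the processing times down to multiples of $\epsilon p_{\max}/n$, which changes any load by at most $\epsilon p_{\max}$. After scaling they are integers of total at most $n^2/\epsilon$. Jobs of rounded size zero are assigned arbitrarily.

\begin{cor}\label{cor:ms}
There is an algorithm for $P||C_{\max}$ with running time polynomial in the input length and $\log(1/\epsilon)$ that computes a schedule of makespan at most $\OPT+\epsilon p_{\max}$ on $m+O(\sqrt{\log m}\,(\log\log(n/\epsilon))^c)$ machines.
\end{cor}
\begin{proof}
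Accept a capacity $C$ if it is at least the largest size and the computed LP solution has value at most $m+1$. Every capacity that is at least the rounded optimum is accepted. Binary search finds an accepted $C$ such that $C-1$ is rejected, so $C$ is at most the rounded optimum. For this capacity $O(m)$ bins suffice, and we apply Corollary~\ref{cor:bp}.
\end{proof}

\begin{cor}\label{cor:sc}
There is an algorithm for the Santa Claus problem on identical machines with running time polynomial in the input length and $1/\epsilon$ that gives a load of at least $\OPT-\epsilon p_{\max}$ to all but $O(\sqrt{\log n}\,(\log\log(n/\epsilon))^c)$ machines.
\end{cor}
\begin{proof}
Find the largest integer $C$ for which job sets of size at least $C$ can be packed fractionally with total weight $m$. This LP is solved by the ellipsoid method, with a knapsack dynamic program separating the dual. The value $C$ is at least the rounded optimum. From a basic solution we create the $O(n^2)$ triples $(-s_j,-a_{j-1},a_j)$, with partial sums as before, and round them with error $k$.

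We view $\rho$ as the possibly empty interval $[-\rho_2,\rho_3)$. If it is nonempty, its length is at most $-\rho_1$. By~\eqref{eq:two} each point $t\in[0,C)$ is covered at least $\xi(\rho_3>t)-\xi(-\rho_2>t)\ge m-3k$ times. Also by~\eqref{eq:two}, after we drop the $2k$ longest intervals, the nonempty ones can be matched to distinct jobs that are at least as long.

The remaining intervals contain $m-5k$ disjoint covers of $[0,C)$. To find them, we grow all covers from left to right and always extend one that ends first. Fewer than $m-5k$ used intervals contain its endpoint, so an unused interval does. Each cover yields a machine of load at least $C$.
\end{proof}

\section{Conclusion}

We showed that the logarithmic additive error for bin packing can be reduced to roughly its square root, unless the item sizes are extremely long. The lower bound for three permutations does not stand in the way, because the additive structure of the sizes provides many useful patterns outside the LP support.

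The main open question is whether the dependence on $C$ can be removed. It enters through the depth of the trees in Lemma~\ref{lem:tree} and, more seriously, through Lemma~\ref{lem:flat}. The proof of that lemma uses that consecutive gaps between sizes can grow geometrically for only $O(\log C)$ steps. A second question is the true order of the gap when $C$ is polynomial in $\OPT$. Our square root arises from balancing the $(\log N)/J$ rounds of Lemma~\ref{lem:thin} against the value $\tO(J)$ of the kit-LP, and we have no evidence that it is tight.

\appendix

\section{Detailed proofs of Section~\ref{sec:relax}}\label{apx:relax}

We first extend~\eqref{eq:dual} to real displacements. For $d\in\mathbb R^3$,
\begin{equation}\label{eq:shift}
2^{u(\tau)}\le\|d\|_\infty\le8\cdot2^H\ \text{ and }\ \sum_id_i\le-\frac{3\|d\|_\infty}{Q}\quad\Longrightarrow\quad f(\tau+d)\le f(\tau)+\pi_\tau .
\end{equation}
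To see this, let $v=\min(H,\lfloor\log\|d\|_\infty\rfloor)$. If $v\ge L$, then rounding the coordinates of $\tau+d$ up to multiples of $2^{v-L}\le\|d\|_\infty/Q$ gives a move at scale $v$, and $f$ is monotone. If $v<L$, then $\tau+d$ is a convex combination of those corners of its unit cube that have sum at most zero. These corners are moves at scale $v$, and $f$ is affine on the cube.

\subsection{Proof of Lemma~\ref{lem:flat}}

\paragraph{Step 1: the set $Z$.}
We fix a line and drop its index. The density of $\mu$ is at most $1$, so $h\le F(z+h)-F(z)\le2^{H+1}+h$. Consequently all logarithms of lengths that occur below lie in $[-3H,2H]$.

A \emph{cell} of level $j$ is a dyadic subinterval of $[0,1)$ of length $2^{-j}$. For $z$ in such a cell $D$ let $\Lambda_j(z)=\log|F(3D)|$. Let $\gamma=1-1/(10L)$, so that $\gamma^L\ge0.9$, $\gamma^{-L-1}\le1.2$ and $5H\gamma^{L^2}\le1$. Let $\theta\in(1/2,1]$ be random with $\log\theta$ uniform. For $L\le j\le2H$ and $h=\theta2^{-j}$ define
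\begin{gather*}
r^+(z)=\log\bigl(F(z+h)-F(z)\bigr),\qquad r^-(z)=r^+(z-h),\\
W_j(z,w)=5+\max_{0\le l\le j-L}\gamma^{j-l}\max\bigl(\Lambda_l(z)-w,\,0\bigr),\qquad Y_j(z)=\int_{r^-(z)}^{r^+(z)}\frac{dw}{W_j(z,w)} .
\end{gather*}
Thus $Y_j$ is the signed asymmetry, damped by a weight that depends only on coarser levels. Since $r^\pm(z)\le\Lambda_{j-L}(z)$, we have $|Y_j|\le\int_0^{5H}dw/(5+0.9w)\le L/100$.

Fix $\theta$ and a cell $D$ of level $j-L$. On $D$ we have $Y_j(z)=\phi(r^+(z))-\phi(r^+(z-h))$ for a single $1$-Lipschitz function $\phi$. The integral over $D$ telescopes, so the average of $Y_j$ over $D$ is $O(H/Q)$.

On an interval $[z_0-2h/3,z_0-h/3]$, the length $F(z+h)-F(z)$ is the sum of the monotone functions $F(z+h)-F(z_0)$ and $F(z_0)-F(z)$, and both are at least $h/3$. The total variation of $r^+$ on this interval is at most the sum of the variations of their logarithms, which is $O(H)$. So $Y_j$ has total variation $O(HQ)$ on $D$. Let $\bar Y_j(z)$ be the supremum of $Y_j$ over the cell of level $j+L$ containing $z$. As $D$ consists of $Q^2$ such cells, the average of $\bar Y_j$ over $D$ is also $O(H/Q)$.

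Call a cell $D'\subseteq D$ of level $j$ \emph{bad} if $F(3D')$ is longer than the image of the part of $D$ to the left of $D'$. Let $P_a$ be the length of the image of the first $a$ cells of level $j$ in $D$. If the $a$-th cell is bad and $3\le a<Q$, then $P_{a+1}>2P_{a-2}$. So only $O(H)$ of the $Q$ cells are bad. Let $B_j(z)$ indicate that $z$ lies in a bad cell of level $j$.

For $L\le j\le2H$ consider the two functions
\begin{equation}\label{eq:mart}
\mathbb E_\theta\prod_l\bigl(1+\bar Y_l/L\bigr)\qquad\text{and}\qquad\prod_l(1+B_l),
\end{equation}
where $l$ ranges over the levels in $[L,j]$ with $l\equiv j\pmod{2L}$. Both are constant on the cells of level $j+L$. Let $z$ be uniform in $[0,1)$ and let $j$ run through one residue class. Each of the two resulting sequences is nonnegative, and in each step its conditional expectation grows by a factor of at most $1+O(H/Q)$. The product of these factors is at most $2$. By the maximal inequality for nonnegative supermartingales, each of the $4L$ sequences exceeds $K^{20}$ with probability at most $2K^{-20}$.

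We mark the closure of $3D'$ for every cell $D'$ of level $j+L$ on which a function in~\eqref{eq:mart} exceeds $K^{20}$. We also mark an interval of length $2K^{-20}$ at either end of $f(\mathbb R)$. Let $Z$ be the union, over the three lines, of the preimages under $f$ of the marked sets. Since $f$ maps $\mu$ to Lebesgue measure, $\mu(Z)\le3(24L+4)K^{-20}\le K^{-19}$.

\paragraph{Step 2: consequences of the hypotheses.}
Let $\tau,v,h_0$ be as in the lemma. Put $j_0=20J+2L^2$ and define $j_1$ by $Qh_0\le2^{-j_1}<2Qh_0$. The levels outside $(j_0,j_1]$ contribute $\tO(J)$ to the sum, so we may assume $j_1>j_0$.

The image $f_i(U_i(\tau,v))$ lies within distance $h_0$ of $z_i$ and is not entirely marked. Hence $z_i$ has distance at least $K^{-20}$ from the ends of $f_i(\mathbb R)$, and for $j\le j_1$ the functions in~\eqref{eq:mart} are at most $K^{20}$ at $z_i$. Let $\psi(y)=y-|y|/50$, so that $\psi(y)\le L\ln(1+y/L)$ for $|y|\le L/100$. Taking logarithms, using Jensen's inequality and summing over the residue classes gives
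\begin{equation}\label{eq:typical}
\mathbb E_\theta\sum_{j=L}^{j_1}\psi(Y_j(z_i))\le\tO(J)\qquad\text{and}\qquad\sum_{j=L}^{j_1}B_j(z_i)\le\tO(J).
\end{equation}

Let $\Delta_i^\pm(h)=|F_i(z_i\pm h)-\tau_i|$. Suppose that $2^{-j_1-1}<h\le K^{-20}/2$, that $h=h'+h''$ with $h',h''\ge0$, and that $\{i,i',i''\}=\{1,2,3\}$. We claim that
\begin{align}
(1-3/Q)\bigl(\Delta^-_{i'}(h')+\Delta^-_{i''}(h'')\bigr)&\le\Delta_i^+(h+\pi_\tau),\label{eq:up}\\
(1-3/Q)\,\Delta_i^-(h-\pi_\tau)&\le\Delta^+_{i'}(h')+\Delta^+_{i''}(h'').\label{eq:down}
\end{align}
For~\eqref{eq:up}, apply~\eqref{eq:shift} with $d_{i'}=-\Delta^-_{i'}(h')$, $d_{i''}=-\Delta^-_{i''}(h'')$ and $d_i$ equal to the left-hand side. For~\eqref{eq:down}, take $d_{i'}=\Delta^+_{i'}(h')$, $d_{i''}=\Delta^+_{i''}(h'')$ and $d_i=-(d_{i'}+d_{i''})/(1-3/Q)$. In both cases $\|d\|_\infty\ge2^v$, because $\max(h',h'')>h_0$. Also $\|d\|_\infty\le8\cdot2^H$, because all lengths involved are at most $2^{H+1}$.

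We have $\pi_\tau\le2h/Q$. Define
\[
e(h)=\frac6Q+\sum_{i,\pm}\log\frac{\Delta_i^\pm((1+2/Q)h)}{\Delta_i^\pm((1-2/Q)h)} .
\]
Then~\eqref{eq:up} and~\eqref{eq:down} give
\begin{equation}\label{eq:add}
\Delta^-_{i'}(h')+\Delta^-_{i''}(h'')\le2^{e(h)}\Delta_i^+(h),\qquad\Delta_i^-(h)\le2^{e(h)}\bigl(\Delta^+_{i'}(h')+\Delta^+_{i''}(h'')\bigr).
\end{equation}
The integral of each logarithmic term against $dh/h$ telescopes. Hence $\mathbb E_\theta\sum_{j=j_0}^{j_1}e(\theta2^{-j})=O(H/Q)$.

\paragraph{Step 3: the damped asymmetries have a small sum.}
Call a level $j\le j_1$ \emph{clean} if $j\ge j_0$ and $B_l(z_i)=0$ for all $i$ and all $l\in[j-L^2,j]$. By~\eqref{eq:typical} only $\tO(J)$ levels are not clean. Let $j$ be clean and $i\ne i'$. For $j-L^2\le l\le j-L$, the definition of a bad cell and~\eqref{eq:up} with $h''=0$ give
\[
\Lambda_l(z_{i'})\le\log\Delta^-_{i'}(2^{L-l})\le1+\log\Delta_i^+(2^{L+1-l})\le1+\Lambda_{l-L-1}(z_i).
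\]
The terms with $l<j-L^2$ in the definition of $W_j$ are at most $1$. Therefore
\[
W_j(z_{i'},w)\le6+1.2\,\bigl(W_j(z_i,w)-5\bigr)=1.2\,W_j(z_i,w)\qquad\text{for }w\in[-3H,2H].
\]

Write $y_i=Y_j(z_i)$, $r_i^\pm=r^\pm(z_i)$ and $e=e(\theta2^{-j})$. By~\eqref{eq:add} we have $r^-_{i'}\le r^+_i+e$ for all $i\ne i'$. Suppose that $y_i<0$, that is, $r_i^+<r_i^-$. For \emph{both} other lines $i'$, the range of integration for $y_{i'}$ then covers $[r_i^+,r_i^-]$, up to an error of $e$ at either end. So $y_{i'}+e\ge|y_i|/1.2$, and the same holds for $i''$. This yields
\[
\psi(y_1)+\psi(y_2)+\psi(y_3)\ge0.98\,(y_{i'}+y_{i''}+2e)-1.02\,|y_i|-2.04\,e\ge\frac{|y_1|+|y_2|+|y_3|}{10}-3e .
\]
The final bound also holds if no $y_i$ is negative. Each level that is not clean contributes $O(L)$ to either side. With~\eqref{eq:typical} we conclude that
\begin{equation}\label{eq:abs}
\mathbb E_\theta\sum_{j=j_0}^{j_1}\sum_i|Y_j(z_i)|=\tO(J).
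\end{equation}

\paragraph{Step 4: removing the damping.}
Let $G(h)$ be the largest of the six lengths $\Delta_i^\pm(h)$. Let $g(h)$ be $e(h)$ plus the logarithm of the ratio between the largest and the smallest of them. The second inequality in~\eqref{eq:add} gives
\begin{equation}\label{eq:double}
G(h)\le2^{1+g(h)}G(h/2).
\end{equation}
Fix $\theta$ and let $g_j=g(\theta2^{-j})$. The inequalities $r^-_{i'}\le r_i^++e$ imply $g_j\le2\max_i|r_i^+-r_i^-|+2e$. Define $V_{j_0-1}=H$ and $V_j=\gamma V_{j-1}+1+g_j$. Then $10L\le V_j=O(HL)$.

Let $w$ lie between $r_i^-$ and $r_i^+$ at level $j$, so that $w\ge\log G(\theta2^{-j})-g_j$. For $l\ge j_0+2$ we have $\Lambda_l(z_i)\le1+\log G(\theta2^{2-l})$, and~\eqref{eq:double} gives $\Lambda_l(z_i)-w\le\sum_{a=l-2}^j(1+g_a)$. For smaller $l$ we use $\Lambda_l(z_i)-w\le5H$. In both cases $\gamma^{j-l}(\Lambda_l(z_i)-w)\le O(V_j)$. So $W_j(z_i,w)=O(V_j)$, and
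\begin{equation}\label{eq:ratio}
g_j/V_j=O\Bigl(\sum_i|Y_j(z_i)|+e(\theta2^{-j})\Bigr).
\end{equation}

Next we write
\[
\ln\frac{V_j}{V_{j-1}}=\ln\frac{V_j}{V_j-g_j}+\ln\Bigl(\gamma+\frac1{V_{j-1}}\Bigr).
\]
The first term is $O(L)\,g_j/V_j$, as one sees by distinguishing whether $g_j\le V_j/2$ and using $\ln V_j=O(L)$. The second term is never positive, and it is at most $-1/(20L)$ if $V_{j-1}\ge20L$. Summing over $j$ shows that $V_{j-1}\ge20L$ holds for only $O(L^2)(1+\sum_jg_j/V_j)$ levels. At all other levels $\min(1,g_j)=O(L)\,g_j/V_j$. Taking the expectation over $\theta$ and using~\eqref{eq:abs} and~\eqref{eq:ratio}, we obtain
\begin{equation}\label{eq:spread}
\int_{2^{-j_1-1}}^{2^{-j_0}}\min(1,g(h))\,\frac{dh}h=\tO(J).
\end{equation}

\paragraph{Step 5: linearity.}
Let $\delta(h)=\min(1,g(h))$ for $h>2^{-j_1-1}$, and $\delta(h)=1$ for smaller $h$. For $j_0<j\le j_1$ and $M=2^{-j}$ let
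\[
\beta_j=\int_0^{2M}\delta(h)\sqrt{h/M}\,\frac{dh}h .
\]
By~\eqref{eq:spread} we have $\sum_j\beta_j=\tO(J)$. Since $\pi_\tau\le M/Q$, it suffices to show that the integrals in the definition of $\eta_j(\tau)$ are $O(\beta_j)\,\sigma M^2$ for some $\sigma$. We may assume $\beta_j\le1/4$.

Let $\Gamma=G(M)$. For $h\le M$, each of the six lengths is within $\Gamma\delta(h)$ of $G(h)$. So for $h=h'+h''\le M$ we have
\[
|G(h)-G(h')-G(h'')|\le3\Gamma\bigl(\delta(h)+\delta(h')+\delta(h'')\bigr).
\]
This is trivial if $\delta(h)=1$, and otherwise it follows from~\eqref{eq:add}. Let $\sigma(h)=2h^{-2}\int_0^hG$. Averaging over $h'\in[0,h]$ gives
\[
|G(h)-h\sigma(h)|\le A(h):=3\Gamma\Bigl(\delta(h)+\frac2h\int_0^h\delta\Bigr).
\]
Moreover $|\sigma'(h)|=2|G(h)-h\sigma(h)|/h^2\le2A(h)/h^2$. With $\sigma=\sigma(M)$, exchanging the order of integration gives $\int_0^Mh\,|\sigma(h)-\sigma|\,dh\le\int_0^MA$. Therefore
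\[
\int_0^M|G(h)-\sigma h|\,dh\le2\int_0^MA=6\Gamma\int_0^M\delta(h)\Bigl(1+2\ln\frac Mh\Bigr)dh=O(\beta_j\Gamma M).
\]
The same bound follows for each $\Delta_i^\pm$ in place of $G$.

It remains to compare $\Gamma$ with $\sigma M$. Since $\beta_j\le1/4$, we have $\delta(h)<1$ on at least half of $[M,2M]$. For these $h$, \eqref{eq:double} gives $G(h/2)\ge\Gamma/4$. Hence $\int_0^MG\ge\Gamma M/16$, that is, $\Gamma\le8\sigma M$. \qed

\subsection{Proof of Lemma~\ref{lem:sum}}

Let $I$ be a dense node of height $v$ on line $i$ with parent $\hat I$. Let $I^\to$ be the part of $3\hat I$ to the right of $3I$, and let $a(I)=\min(\mu(I),\mu(I^\to))$. For a root we set $a(I)=0$.

Let $\tau$ be a witness of $I$, and write $U_{i'}=U_{i'}(\tau,v)$. We have $I^\to\subseteq[\tau_i,\tau_i+5|I|]$. Applying~\eqref{eq:shift} with $d_i=5|I|$ and $d_{i'}=-6|I|$ for one other line $i'$ shows that $\mu(U_{i'})\ge a(I)-\pi_\tau$. This inequality clearly holds for $i'=i$ as well.

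Call $\tau$ \emph{useful} if $\pi_\tau\le a(I)/2$ and if, on all three lines, $\mu(U_{i'})\le K^{19}a(I)$ and $U_{i'}\not\subseteq Z$. Call $I$ \emph{good} if $a(I)\ge4^{-H}$ and $I$ has a useful witness. A witness that is not useful satisfies
\[
a(I)\le2\pi_\tau+\sum_{i'}\Bigl(K^{-19}\mu(U_{i'})+2\mu(U_{i'}\cap Z)\Bigr).
\]
We multiply this by $\omega_I(\tau)$ and sum over all witnesses of all nodes without a useful witness. By Lemma~\ref{lem:stop}(b), each $\pi_\tau$ receives total weight at most $9H/K$, and each position lies in sets $U_{i'}$ of total weight $O(HK^{11})$. Also, only $O(2^H)$ nodes have positive measure. Therefore
\begin{equation}\label{eq:good}
\sum_{I\text{ dense, not good}}a(I)=O\bigl(H\Pi/K+HK^{-8}+2^{-H}\bigr)\le\frac{1+\Pi}{Q^9}.
\end{equation}

Call a position $t\in\Omega$ \emph{typical} if
\begin{enumerate}
\item[(i)] $\mu(I\cap[t,\infty))\ge\mu(3I)/Q$ for every node $I\ni t$, and
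\item[(ii)] every dense node $I\ni t$ with $\mu(I)\le Q^2a(I)$ is good.
\end{enumerate}
Condition (i) fails on a set of measure at most $\sum_I\mu(3I)/Q\le3(H+1)/Q$. By~\eqref{eq:good}, condition (ii) fails on a set of measure at most $(1+\Pi)/Q^7$.

Let $\mathcal L(t)$ be the set of dense nodes $I$ with $t\in I^-$. The sum in the lemma equals $\int\sum_{I\in\mathcal L(t)}\eta(I)\,d\mu(t)$, and the integrand is at most $H$. So it suffices to bound the integrand by $\tO(J)$ for typical $t$. From one member of $\mathcal L(t)$ to the next lower one the measure at least halves. By (i) we have $\mu(I)\le\mu(3I)\le Q\mu(I)$ for all of them.

Let $I_0$ be the lowest dense node containing $t$. Only $O(J)$ nodes $I'\in\mathcal L(t)$ have $\mu(3I')\le K^{20}\mu(3I_0)$. Call the others \emph{large}, and assume that there is one. For $I\ni t$ let $R(I)=\mu(3I\cap[t,\infty))$. Then $\mu(3I)/Q\le R(I)\le\mu(3I)$ and $R(\hat I)=R(I)+\mu(I^\to)$. At a large node $R$ exceeds $2R(I_0)$. So some ancestor $I$ of $I_0$ satisfies $R(I)\le2R(I_0)$ and $\mu(I^\to)\ge R(I_0)/H$. For this node
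\[
\mu(3I)\le2Q\,\mu(3I_0)\qquad\text{and}\qquad\mu(I)\le2QH\,a(I).
\]
By (ii) the node $I$ is good. Lemma~\ref{lem:flat} applies to its useful witness $\tau$ with $h_0=K^{19}a(I)\le K^{20}\mu(3I_0)$.

Every large node $I'$ is an ancestor of $I$ and has $2^{-j(I')}\ge h_0$. In particular $\eta(I')\le\eta_{j(I')}(\tau)$. Each value of $j(I')$ occurs for $O(L)$ members of $\mathcal L(t)$. Hence the large nodes contribute $\tO(J)$. \qed

\subsection{Proof of Lemma~\ref{lem:value}}

The kit-LP is feasible and bounded. We dualize~\eqref{lp:supply} and~\eqref{lp:tail}. Since the variables $x$ occur in no other constraint, the optimal multipliers satisfy~\eqref{eq:dual}. So it suffices to find, for any $\mu$ and $\pi$ satisfying~\eqref{eq:dual}, a solution of~\eqref{lp:kits}--\eqref{lp:end} with
\begin{equation}\label{eq:lagr}
12E\sum_I(\lambda_I+\zeta_I)\mu(I)+\sum_{\tau,\kappa}y_{\tau\kappa}\sum_{\rho\in\kappa}\bigl(\pi_\tau+f(\tau)-f(\rho)\bigr)\le\tO(J)+\frac{\Pi}{2Q}.
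\end{equation}
Our solutions come from a finite set. We may therefore mix a small amount of the uniform measure into $\mu$, increase $\pi$ accordingly, and pass to the limit. So we assume that $\mu$ has positive density on $\Omega$.

Let $\eta_0$ be a sufficiently small absolute constant. Call a node \emph{flat} if it is dense and $\eta(I)\le\eta_0$. For each flat node we set $\alpha_I=1$ and give weight $12E$ to one kit, which we choose below. For every other active node we set $\lambda_{I^-}=1$. We set $\zeta_I=1$ if $I$ is not flat but its parent is. All remaining variables are zero.

Let $\Sigma$ be the sum in Lemma~\ref{lem:sum}. We show that the left-hand side of~\eqref{eq:lagr} is $\tO(J+\Sigma)$. This suffices, because $Q$ exceeds any fixed power of $L$ when $H$ is large.

\paragraph{Flat nodes.}
Let $I$ be flat. Let $\tau$, $\sigma$ and $M=2^{-j(I)}$ attain $\eta=\eta(I)$, and put $\ell_i(t)=z_i+(t-\tau_i)/\sigma$. Since $F_i$ is monotone, the integral bound implies $|F_i(z_i+h)-\tau_i-\sigma h|\le2\sqrt\eta\,\sigma M$ for $|h|\le M/2$. We now exchange the two axes, which preserves the area between the graphs. On the window $|t-\tau_i|\le\sigma M/4$ this gives $|f_i-\ell_i|\le2\sqrt\eta M$ and $\int|f_i-\ell_i|\le\eta\sigma M^2$.

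We have $M/2^{11}<\mu(3I)\le M/2^{10}$. So $3I$ lies in the window of its line, and $M/7000\le|I|/\sigma\le M/3000$. Consequently the following holds on each of the three intervals $U_i=U_i(\tau,v(I))$. Every subinterval of length $w\ge|I|/4$ has measure $(1\pm0.01)\,w/\sigma$, and
\begin{equation}\label{eq:flat}
\sup_{U_i}|f_i-\ell_i|=O(\mu(I)),\qquad\frac1{|I|}\int_{U_i}|f_i-\ell_i|=O(\eta\,\mu(I)),\qquad\pi_\tau=O(\eta\,\mu(I)).
\end{equation}

Define $\chi(I)=\eta(I)\mu(I)$ for flat nodes, $\chi(I)=\mu(I)$ for nodes with $\zeta_I=1$, and $\chi(I)=0$ otherwise. If $I$ is dense and $I$ or its parent is flat, then $\mu(I)\le3\mu(I^-)$. The nodes with $\zeta_I=1$ that are not dense are disjoint. Hence $\sum_I\chi(I)=O(1+\Sigma)$. This bounds the cost of $\zeta$.

\paragraph{The cost of $\lambda$.}
The dense nodes contribute at most $\Sigma/\eta_0$ to $\sum_I\lambda_I\mu(I)$. Let $B$ be a maximal node that is not dense. Consider an active node $I\subseteq B$ with $v(I)\le v(B)-L-5$. Its interior contains a coordinate of a move of some $\tau$, and this move has a scale $v<v(I)+L$. So $\tau_i\in3B$ and $u(\tau)<v(B)$, and $I$ is within distance $10Q|I|$ of $\tau_i$. There are fewer than $K$ such triples. Therefore $B$ contains $O(KQH)\le K^2$ active nodes in total.

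Group these nodes by the number $r$ of light children on the path from $B$ to them. The light children of the nodes in group $r$ are disjoint, and each has measure at most $2^{-r}\mu(B)$. So $B$ contributes at most $\sum_r\min(1,K^22^{-r})\,\mu(B)=O(J)\,\mu(B)$. The nodes $B$ are disjoint, so together they contribute $O(J)$.

\paragraph{The cost of the kits.}
Let $I$ be a flat node of height $v$, say on line $1$, and let $\tau$ and $\ell_i$ be as above. Let $w=2^{\max(v-L,0)}$. Choose $b$ uniformly among the multiples of $w$ in $[\tau_2,\tau_2+|I|)$. This determines a kit for $I$. All its triples lie within distance $3|I|$ of $\tau$, so $\tau$ supplies it. Each member $\rho$ has sum zero, so $\sum_i\ell_i(\rho_i)=f(\tau)$ and
\[
\pi_\tau+f(\tau)-f(\rho)\le\pi_\tau+\sum_i|f_i-\ell_i|(\rho_i).
\]
By monotonicity, $|f_i-\ell_i|(t)\le w/\sigma+w^{-1}\int_{t-w}^{t+w}|f_i-\ell_i|$. The coordinates $\rho_2$ and $\rho_3$ are uniform on progressions with $|I|/w$ terms and step $w$. By~\eqref{eq:flat}, their terms and $\pi_\tau$ have expectation $O(\chi(I)+2^{-\min(v,L)}\mu(I))$.

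The coordinate $\rho_1$ is not random, so we need a pointwise bound. For a flat node $I'$, let $\ell^{I'}$ denote its affine function on its own line. We descend from $I$ through nodes whose closure contains $\rho_1$. We stop at the first node that is not flat, or after $L$ steps. For consecutive flat nodes $I'$ and $I''$ on this path, \eqref{eq:flat} shows that $|\ell^{I'}-\ell^{I''}|$ is $O(\chi(I')+\chi(I''))$ on average over $I''$. As the difference is affine, this bound holds on the whole closure of $I''$.

At the last node $I''$, with parent $I'$, we have $|f_1-\ell^{I'}|(\rho_1)=O(\mu(I''))$. Here either $\mu(I'')=\chi(I'')$ or $\mu(I'')\le(2/3)^L\mu(I)\le\mu(I)/H$. So
\[
|f_1-\ell_1|(\rho_1)=O\Bigl(\frac{\mu(I)}H+\sum_{I'\subseteq I,\ v(I')\ge v-L}\chi(I')\Bigr).
\]

We choose $b$ so that the cost of the kit is at most its expectation. A kit has at most $4L$ members, each $\chi(I')$ is counted for at most $L+1$ nodes $I$, and the nodes of each height have total measure $1$. Hence the total cost of the kits is $O(EL^2(1+\Sigma))$. \qed

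\section{Details on the rounding algorithm}\label{apx:round}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
We regard each variable as a multiset of positions, namely the coordinates of its triples. We add one more position on a fourth line, which is the index of its class. Each variable then has at most $d=12L+1$ positions. A \emph{test} is a function from the positions to $[-1,1]$. Its \emph{value} is the sum, over all variables, of the variable times the sum of the test over its positions.

A \emph{frame} is a pair $(I,q)$ such that $v(I)>0$ and $2^q$ divides $v(I)$. Its \emph{parts} are the nodes $2^q$ levels below $I$. Let $\psi_I(a)$ be the fraction of $I$ that lies to the left of $a$, so that $\Phi_I$ is the change in the value of $\psi_I$. The \emph{tests of the frame} are all tests that are affine on $I$ and zero elsewhere, together with $\psi_{I'}-\psi_I$, where $I'$ is the part reached along designated children. They span a space of dimension at most $3$, vanish outside $I$, and are affine on each part.

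Let $b=4d(\log H+1)$. At any time let $n(I)$ be the number of positions of fractional variables in $I$, and let $n^*(I)=\min(b,n(I))$. A frame is \emph{tight} if the sum of $n^*$ over its parts is at least $2b$. A node of height $0$ is tight if $n(I)\ge2b$. As long as fractional variables remain, we change them until one becomes integral, while preserving the values of the tests of all tight frames and of the indicators of all tight nodes. Variables that are integral are never changed again, so nothing becomes tight again.

We check that this is possible when there are $p>0$ fractional variables. Fix $q$, and add up $\sum_{\text{parts }I'}n^*(I')-n^*(I)$ over all frames $(I,q)$. The sum telescopes to at most $dp$. Each term is nonnegative, and it is at least $b$ if the frame is tight. So there are at most $3(\log H+1)dp/b+dp/(2b)<p$ equations. Passing to a vertex in each step keeps the encoding lengths polynomial.

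Consider a frame at the first time at which it is not tight. At most one of its parts has $n(I')\ge b$, and the other parts contain fewer than $2b$ positions of fractional variables. So between any two times, the value of a test of the frame changes by at most $2b$ plus the change, between two times, of a test that is affine on a single part and zero elsewhere.

For a test that is affine on a node $I$, we use the frame $(I,q)$ with the largest possible $q$. The height of its parts is divisible by $2^{q+1}$, so after at most $\log H+1$ such steps we reach height $0$. There the change is at most $2b$. Thus every test of a frame changes by $O(b\log H)=O(L^3)$, and so does the sum of each class.

A path of designated children splits into $O(\log H)$ frames, and the two children of a node have opposite differences $\Phi_{I'}-\Phi_I$. This proves (b). If $I$ is a root, then $\psi_I$ is affine on each of the $O(1)$ roots of its line that contain positions. This proves (a).
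\end{proof}

For Lemma~\ref{lem:thin} we need a version of the pairing argument for two permutations that leaves many independent choices of sign.

\begin{lem}\label{lem:pairs}
Let $V$ be a set of at most $N$ elements with two linear orders. In polynomial time we can find disjoint groups of at most $K^5$ elements each, which cover all but $O(|V|/K+1)$ elements, and a sign for each covered element, with the following property. If the signs in each group are multiplied by an arbitrary number in $[-1,1]$, then their total sum is zero, and their sum over any prefix of either order is at most $5$ in absolute value.
\end{lem}
\begin{proof}
We cut each order into blocks of $K$ consecutive elements, where the last block may be smaller. The blocks are the vertices of a bipartite multigraph with edge set $V$, so there are at most $2|V|/K+2$ vertices.

To \emph{pair up} a set of edges means the following. We discard a forest so that all degrees become even, and at each vertex we pair consecutive remaining edges in the order of that vertex. The pairs link the edges into closed trails. We start by pairing up $V$.

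Call a closed trail \emph{long} if it has more than $K^5$ edges. While there are long trails, we cut them into segments of between $K^2$ and $2K^2$ edges. A \emph{crossing} is an unmarked vertex together with two pairs at this vertex, each of which lies inside a segment. Initially no vertex is marked. We choose a maximal family of crossings whose vertices are distinct and whose segments are all distinct and pairwise non-adjacent. Let $z$ be its size.

Suppose that $z\ge|V|/K^3$. Cutting the trails at the $2z$ chosen pairs gives $2z$ arcs of at least $K^2$ edges each. We view them as the edges of a multigraph on the $z$ crossings. At least $3z/2$ arcs have at most $2K^3$ edges. A multigraph of average degree at least $3$ on $z$ vertices has a cycle, possibly a loop, of length $O(1+\log z)$~\cite{AHL}. We take such a cycle among these arcs. At each of its vertices we pair the two arc ends on the cycle with each other, pair the two other ends with each other, and mark the vertex. The cycle is now a closed trail with $O(K^3H)\le K^5$ edges, and it has at least $K^2$ edges for each newly marked vertex. Then we repeat. Trails that are not long are never changed, so at most $|V|/K^2$ vertices are ever marked and the process ends.

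Suppose that $z<|V|/K^3$. From the long trails we discard the segments of the chosen crossings and their neighbors, all edges at marked vertices or at vertices of chosen crossings, and the first and last edge of each segment. These are $O(|V|/K)$ edges. By maximality, any two segments that still have edges at a common vertex are adjacent. So each vertex meets at most two segments. We pair up the remaining edges of each segment separately, which discards $O(|V|/K+1)$ further edges. No long trail remains.

The closed trails are our groups. They have even length, and we alternate the signs along them. The two edges of a pair then cancel for any choice of multipliers. A prefix splits at most one block. In this block it separates at most one of the initial pairs, at most two pairs created when the block was marked, and at most two pairs from the final step.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
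We treat each stop line $i$ separately and proceed in rounds. Let $V$ be the set of fractional triples with stop line $i$ whose stop node has at least $K^7$ fractional triples. For each such node we split these triples into blocks of between $K^7$ and $2K^7$ triples that are consecutive in coordinate $i$.

A round first rounds the weights in $V$ to multiples of $1/Q$ with error $1$, using Lemma~\ref{lem:tree}. Then it performs the following step for $q=L,L-1,\dots,1$. Let $V'$ consist of the triples in $V$ that have not been set aside in this round and whose weight is an odd multiple of $2^{-q}$. We apply Lemma~\ref{lem:pairs} to $V'$, ordered by the two coordinates other than $i$. Consider the polytope of all multipliers in $[-1,1]$ for which the signed sum over each block is zero. We take a vertex of this polytope and add $2^{-q}$ times the multiplied signs to the weights. The weights stay nonnegative.

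At most $|V|/K^7$ multipliers differ from $\pm1$. We set aside their groups and the uncovered triples, which makes $O(|V|/K)$ triples in total. All other weights in $V'$ are now multiples of $2^{1-q}$. At the end of the round only $O(L|V|/K)\le|V|/\sqrt K$ triples of $V$ are fractional. Hence there are at most $2(\log N)/J+1=O(J)$ rounds.

In each round the total weight changes by at most $1$, and the tail on the two other lines changes by at most $1+5\sum_q2^{-q}\le6$. On line $i$ the bit steps preserve the sum of each block. So the triples of one stop node change the tail by at most $2K^7$. They do so only at positions between two of their coordinates, and such positions lie in a stop interval. Each position lies in at most $H$ stop nodes. Over all rounds the change is therefore $O(JHK^7)\le K^8$ on the stop intervals and $O(J)$ elsewhere.
\end{proof}

\end{document}
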